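\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}\newtheorem{remark}{Remark}[section]
\theoremstyle{plain}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}

\title{Quantum ergodicity for contact sub-Riemannian Laplacians in any dimension:\\
constant frequencies and generic failure}
\author{Claude}
\date{Autonomous unpublished manuscript}

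\begin{document}
\maketitle

\begin{abstract}
A sub-Riemannian metric on a closed contact manifold of dimension $2d+1$ has $d$ frequencies at each point. Quantum Ergodicity (QE) is known to follow from the ergodicity of the Reeb flow when $d=1$ (Colin de Verdi\`ere, Hillairet and Tr\'elat) and when all frequencies are equal (Benedetto). We prove it whenever the frequencies are constant, whatever their resonances.

The same statement for arbitrary metrics is false. If $d\geq 2$ then, for an open and dense set of metrics, QE fails for almost every choice of the volume. It can fail for the Popp volume while all the relevant flows are Anosov. The reason is that a positive proportion of the eigenfunctions follows the lowest Landau level.

For variable frequencies, we prove a substitute for QE which allows the Landau levels to cross, under a condition on the resonances of order at most four. Finally, in dimensions three and five, we show that QE holds for all compact perturbations of the Laplacian if and only if the frequencies are constant and the Reeb flow is ergodic.
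\end{abstract}

\tableofcontents

\section{Introduction and main results}

By the theorem of Shnirelman, Zelditch and Colin de Verdi\`ere \cite{Sh,Ze1,CdV}, most Laplace eigenfunctions of a closed Riemannian manifold with ergodic geodesic flow are equidistributed. Consider more generally a self-adjoint operator on $L^2(M,\mu)$, bounded below, with compact resolvent. By an \emph{eigenbasis} we mean an orthonormal basis $(\phi_n)_{n\geq1}$ of eigenfunctions, with nondecreasing eigenvalues $\lambda_n$. It has the \emph{Quantum Ergodicity} (QE) property if the measures $|\phi_n|^2\mu$ converge weakly along a set of integers of density one.

The first QE theorem for a hypoelliptic operator is due to Colin de Verdi\`ere, Hillairet and Tr\'elat \cite[Theorem A]{CHT1}. It concerns sub-Riemannian (sR) Laplacians on 3D contact manifolds with ergodic Reeb flow. Benedetto \cite{Be} extended it to all dimensions for \emph{contact metric structures}, in which the metric comes from an almost complex structure compatible with the contact form. There are also results in the 4D quasi-contact case \cite{Sa} and in the Grushin case \cite{CHT2}. The present paper asks whether the theorem extends to all contact sR manifolds.

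\medskip

Let $M$ be a closed connected manifold of dimension $2d+1$, let $D\subset TM$ be a co-oriented contact distribution, let $g$ be a metric on $D$, and let $\mu$ be a positive density on $M$. All these data are smooth. We set $L=-\triangle_{sR}$, where $\triangle_{sR}=\operatorname{div}_\mu\nabla$ and $\nabla$ is the horizontal gradient.

Given a contact form $\alpha$ defining $D$, write $d\alpha_{|D}=g(J\cdot,\cdot)$. The eigenvalues of $J$ are $\pm ib_1,\dots,\pm ib_d$, where $0<b_1\leq\dots\leq b_d$ are continuous functions. Their sum $\frac12\tr\sqrt{-J^2}$ is smooth. Hence there is a unique contact form $\alpha_g$, compatible with the co-orientation, for which
$$
b_1+\dots+b_d=1 .
$$
We call $b=(b_1,\dots,b_d)$, normalized in this way, the \emph{frequencies} of $g$. We denote by $Z$ the Reeb vector field of $\alpha_g$ and by $\nu$ the probability measure proportional to $|\alpha_g\wedge(d\alpha_g)^d|$.

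The case treated in \cite{CHT1} is $d=1$, and the one treated in \cite{Be} is $b_1=\dots=b_d$. The frequencies are constant exactly when the nilpotent approximations at all points of $M$ are isometric. In that case $\nu$ is the normalized Popp measure.

\begin{customthm}{A}\label{thmA}
Assume that the frequencies are constant and that the Reeb flow is ergodic on $(M,\nu)$. Then every eigenbasis of $L$ has the QE property, with limit $\nu$. The same holds for $L+K$, for every compact self-adjoint operator $K$.

Moreover, for every real-valued eigenbasis of $L$, there is a set of density one along which
$$
\langle A\phi_n,\phi_n\rangle\longrightarrow\frac12\int_M\big(a(q,\alpha_g(q))+a(q,-\alpha_g(q))\big)\,d\nu(q)
$$
for all classical pseudo-differential operators $A$ of order $0$, where $a$ is the principal symbol of $A$. For a complex-valued eigenbasis, this holds for even symbols.
\end{customthm}

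No arithmetic condition is imposed on $b$. For flat Heisenberg manifolds with arbitrary constant frequencies, Letrouit \cite{Le} proved that the quantum limits carried by the characteristic cone are Reeb invariant. He also remarked that this should not be expected for variable frequencies.

\paragraph{Landau levels.}
When the frequencies vary, one Reeb flow is not enough. For $k\in\N^d$, where $\N=\{0,1,\dots\}$, we set
$$
\ell_k=\sum_{j=1}^d(2k_j+1)b_j=1+2k\cdot b,\qquad W=\sum_{k\in\N^d}\ell_k^{-d-1}.
$$
We call $\ell_k$ a \emph{Landau level} and $W$ the \emph{Weyl density}. Let $\nu_k$ and $w$ be the probability measures proportional to $\ell_k^{-d-1}\nu$ and to $W\nu$. Where $\ell_k$ is smooth, we denote by $Z_k$ the Reeb vector field of $\alpha_g/\ell_k$; it preserves $\nu_k$. Thus $Z_0=Z$ and $\nu_0=\nu$. The measure $w$ is the local Weyl measure of \cite{CHT1,CHT2}.

Let $\Gamma=\{m\in\Z^d\mid m\cdot b\equiv0\}$ be the lattice of permanent resonances, and let $|m|=\sum|m_j|$. The other resonances of order at most $r$ occur on the closed set
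$$
\mathcal R_r=\{q\in M\mid m\cdot b(q)=0\ \text{for some } m\in\Z^d\setminus\Gamma \text{ with } |m|\leq r\}.
$$
Outside $\mathcal R_2$ the frequencies have constant multiplicities, so they are smooth. We say that $Z_k$ is \emph{ergodic on} an open set $U$ of full measure if the constants are the only $h\in L^2(M)$ such that $Z_kh=0$ in $\mathcal D'(U)$. For $U=M$ this is the usual notion.

\begin{customthm}{B}\label{thmB}
Assume that $\mathcal R_4$ has measure zero and that every $Z_k$ is ergodic on $M\setminus\mathcal R_3$. Then, for every eigenbasis of $L$, there is a set of density one along which all weak limit points of $|\phi_n|^2\mu$ belong to the closed convex hull of $\{\nu_k\mid k\in\N^d\}$.
\end{customthm}

Resonances of order five or more are unrestricted. In Section \ref{sec:ex} we give a nonempty open set of metrics satisfying these assumptions.

Our next result shows that the convex hull cannot be replaced with a single measure. We say that the level $k$ is \emph{isolated} if, for every $l\in\N^d$, the function $\ell_l-\ell_k$ vanishes either everywhere or nowhere. The level $k=0$ is isolated for every metric. We set
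$$
\rho_k=\#\{l\in\N^d\mid \ell_l\equiv\ell_k\}\ \frac{\int_M\ell_k^{-d-1}\,d\nu}{\int_MW\,d\nu}\in(0,1).
$$
Fix real functions $v_1,v_2,\dots$ spanning a dense subspace of $C^\infty(M,\R)$, with $\|v_j\|_{C^j}\leq2^{-j}$. ``Almost every $u$'' refers to $u=\sum t_jv_j$, where the $t_j$ are independent and uniformly distributed in $[-1,1]$. Fix also $\kappa\in\{0,1\}$, and let $L_u$ be the operator associated with
\begin{equation}\label{family}
g_u=e^{2\kappa u}g,\qquad \mu_u=e^{(2d+2)u}\mu .
\end{equation}
If $\kappa=0$, only the volume varies. If $\kappa=1$ and $\mu$ is the Popp measure of $g$, then $\mu_u$ is the Popp measure of $g_u$. In both cases $b$ and $W$ do not depend on $u$. In the next statement, $\nu_k$, $Z_k$ and $\rho_k$ are those of $g_u$.

\begin{customthm}{C}\label{thmC}
Let $(M,D,g)$ and $\mu$ be arbitrary. For almost every $u$, every eigenbasis of $L_u$ has the following properties.
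\begin{enumerate}
\item For each isolated level $k$, there is a set $S_k$ of integers, of density $\rho_k$, along which the Ces\`aro means of $|\phi_n|^2\mu_u$ converge to $\nu_k$. If $Z_k$ is ergodic, one can choose $S_k$ so that $|\phi_n|^2\mu_u\to\nu_k$ along $S_k$.
\item If $W$ is not constant, the eigenbasis does not have the QE property.
\end{enumerate}
\end{customthm}

For $d\geq2$, the metrics with nonconstant $W$ form an open and dense set. For $d=2$, they are exactly the metrics with nonconstant frequencies (Lemma \ref{lem:W}). Hence, in dimension five, Theorems \ref{thmA} and \ref{thmC} cover all metrics with ergodic Reeb flow: QE holds for every volume if the frequencies are constant, and fails for almost every volume otherwise. Stronger dynamical assumptions do not restore QE.

\begin{corollary}\label{cor:counter}
In every odd dimension $2d+1\geq5$, there is a closed contact sR manifold on which all the $Z_k$ generate smooth Anosov flows, but no eigenbasis of the sR Laplacian associated with the Popp measure has the QE property.
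\end{corollary}

Our last result is a converse to Theorem \ref{thmA}. We say that QE is \emph{stable} for $L$ if it holds for every eigenbasis of $L+K$, for every compact self-adjoint $K$.

\begin{customthm}{D}\label{thmD}
If QE is stable for $L$, then $W$ is constant and the Reeb flow is ergodic. In dimensions three and five, QE is stable if and only if the frequencies are constant and the Reeb flow is ergodic.
\end{customthm}

\begin{remark}
Three questions are left open. We do not know whether the failure of QE in Theorem \ref{thmC} holds for every $u$. In dimension at least seven, $b$ may vary inside a level set of $W$, and we do not settle this exceptional case in general. Finally, Theorem \ref{thmB} does not describe what happens when the flows cross a hypersurface of resonances of order three.
\end{remark}

\paragraph{Ideas of the proofs.}
We use the classical scheme, a Weyl law followed by a variance estimate, within the Heisenberg calculus. As in \cite{Be}, we work with almost invariant projectors onto Landau levels. Their construction is standard in adiabatic theory \cite{NS} and is related to generalized Szeg\H o projectors \cite{BdMG}. Level-by-level QE for matrix-valued Hamiltonians without crossings is due to Bolte and Glaser \cite{BoG}. Vector fields depending on the level were found by Arnaiz and Rivi\`ere \cite{AR} for perturbed 3D operators.

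We use neither a full normal form nor an Egorov theorem. The transport along $Z_k$ is obtained by commuting $L$ with a contact vector field. To pass through crossings, we construct the projectors from an auxiliary differential operator which almost commutes with $L$ and whose levels do not cross.

For Theorem \ref{thmC}, quasimodes must be compared with true eigenfunctions. The idea of doing so for almost every value of a parameter, through the velocities of the eigenvalues, comes from Hassell \cite{Ha} and Gomes \cite{Go}. Our version rests on the semiconcavity of the sum of the first $N$ eigenvalues and needs no dynamical assumption. Theorem \ref{thmD} is in the spirit of the converses to Shnirelman's theorem given by Sunada \cite{Su} and Zelditch \cite{Ze2}.

\paragraph{Organization of the paper.}
Section \ref{sec:prelim} describes the symbol of $L$ and its variation under contact flows. Section \ref{sec:ex} contains examples, including Corollary \ref{cor:counter}. The Weyl law is the subject of Section \ref{sec:weyl}, and the projectors are built in Section \ref{sec:proj}. Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{sec:var}, Theorem \ref{thmC} in Section \ref{sec:C}, and Theorem \ref{thmD} in Section \ref{sec:D}. Appendix \ref{app} states the facts that we need from the Heisenberg calculus.

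\section{Geometric and microlocal preliminaries}\label{sec:prelim}

\subsection{Symbols}
We write $\Psi_H^r$ for the Heisenberg pseudo-differential operators of order $r$. Horizontal vector fields have order $1$ and $Z$ has order $2$. From now on, orders are understood in this sense, except for operators called classical. The sign $\equiv$ between operators means equality modulo smoothing operators.

The principal symbol $\sigma_r(A)$ is a pair $a=(a^+,a^-)$ of families of operators on $L^2(\R^d)$, indexed by $q\in M$. They are the Weyl quantizations of two functions on $D_q^\star$. Operations on pairs are componentwise, and we set $\varsigma=(1,-1)=\sigma_2(-iZ)$. A \emph{Schwartz symbol} is a pair whose Weyl symbols are Schwartz functions depending smoothly on $q$.

Both components of $H=\sigma_2(L)$ are quantizations of the co-metric $g^\star$. They are harmonic oscillators with eigenvalues $\ell_k(q)$, $k\in\N^d$. The operator $R=(L+1)^{-1}$ belongs to $\Psi_H^{-2}$ and has symbol $H^{-1}$.

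\subsection{Bands}\label{sec:bands}
A \emph{band} over an open set $U\subset M$ is a pair $(\ell,\pi)$, where $\ell$ is a positive smooth function on $U$ and $\pi$ is a Schwartz symbol made of orthogonal projectors of finite rank, such that $H\pi=\ell\pi$. We do not require $\pi$ to project onto the whole eigenspace. We use two constructions.

\paragraph{Isolated levels.}
The complex structure $J(-J^2)^{-1/2}$ is smooth, is compatible with $d\alpha_g$, and preserves $g$. In a local unitary frame for it, $H$ therefore preserves the span of the Hermite functions of degree $n$, for each $n$. The corresponding block of $H$ is a smooth matrix with eigenvalues $\ell_k$, $|k|=n$, and its derivatives in $q$ are $\mathrm O(1+n)$.

If $k$ is isolated, it follows from the Riesz formula that the eigenprojector $\pi_k$ of $H$ for $\ell_k$ is smooth, and so is $\ell_k$. Hence $(\ell_k,\pi_k)$ is a band over $M$. The block structure also shows that $(H-\ell_k)^{-1}(1-\pi_k)$ preserves smooth families of Schwartz functions.

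\paragraph{General levels.}
Let $U=M\setminus\mathcal R_3$. Near each point of $U$ there is a smooth symplectic frame in which
$$
H=\sum_{j=1}^db_j(q)I_j,\qquad I_j=-\partial_{x_j}^2+x_j^2 .
$$
Choose $\beta\in(0,+\infty)^d$ such that $\{m\in\Z^d\mid m\cdot\beta=0\}=\Gamma$. Any positive vector in the linear span of $b(M)$ will do, outside countably many proper subspaces. Note that $\beta_i=\beta_j$ whenever $b_i\equiv b_j$. Multiplying $g$ by $b_j/\beta_j$ on $\ker(J^2+b_j^2)$, we obtain a smooth metric on $D_{|U}$. Let $L'$ be the nonnegative sR Laplacian associated with this metric and with $\mu$. Its symbol is
$$
H'=\sum_{j=1}^d\beta_jI_j .
$$
Let $\pi_k$ be the eigenprojector of $H'$ for the eigenvalue $\sum(2k_j+1)\beta_j$. Its range is spanned by the Hermite functions whose multi-indices lie in $k+\Gamma$. Hence $(\ell_k,\pi_k)$ is a band over $U$. It agrees with the previous one if $k$ is isolated.

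Let $\mathcal I\subset\N^d$ be a set of representatives of the classes modulo $\Gamma$. The $\pi_k$, $k\in\mathcal I$, are mutually orthogonal and their sum is the identity.

\subsection{Contact vector fields}
For a smooth real function $f$, let $X_f$ be the unique vector field whose flow preserves $D$ and such that $\alpha_g(X_f)=f$. If $\ell>0$, then $X_\ell$ is the Reeb vector field of $\alpha_g/\ell$. The operator
$$
T_f=-i\Big(X_f+\frac12\operatorname{div}_\mu X_f\Big)
$$
is symmetric, of order $2$, with symbol $\varsigma f$.

\begin{lemma}\label{lem:contact}
The differential operators $[L,T_f]$ and $[L',T_f]$ have order $2$. If $(\ell,\pi)$ is a band over $U$ and $\varphi\in C_c^\infty(U,\R)$, then
$$
\pi\,\sigma_2\big(i[L,T_{\ell\varphi}]\big)\,\pi=\ell\,(X_\ell\varphi)\,\pi .
$$
\end{lemma}

\begin{proof}
The statements are local, so we may assume that $f$ has compact support. Let $\Phi_t$ be the flow of $X_f$. Up to conjugation by a positive function, $e^{itT_f}Le^{-itT_f}$ is the pullback of $L$ by $\Phi_t$. Since $\Phi_t$ preserves $D$, this is a smooth family of differential operators of order $2$, whose symbol $H_t$ is the co-metric of $\Phi_t^\star g$. Differentiating at $t=0$, we find that $i[L,T_f]$ has order $2$ and symbol $-\dot H_0$. The same argument applies to $L'$.

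Write $\Phi_t^\star\alpha_g=e^{\theta_t}\alpha_g$. The map $e^{-\theta_t/2}d\Phi_t:D_q\to D_{\Phi_t(q)}$ is symplectic, so it transports Weyl symbols and respects their product. It transports $H(\Phi_t(q))$ to $e^{\theta_t(q)}H_t(q)$, and $\pi(\Phi_t(q))$ to a projector $\pi_t(q)$ which is smooth in $t$. Therefore
$$
H_t\pi_t=\ell_t\pi_t,\qquad\text{where }\ \ell_t=e^{-\theta_t}\,\ell\circ\Phi_t .
$$
Differentiating this identity and multiplying it on the left by $\pi$, we get $\pi\dot H_0\pi=\dot\ell_0\,\pi$.

Now take $f=\ell\varphi$. We have $\Phi_t^\star(\alpha_g/\ell)=\alpha_g/\ell_t$ and $(\alpha_g/\ell)(X_f)=\varphi$. Cartan's formula, evaluated on $X_\ell$, gives $\mathcal L_{X_f}(\alpha_g/\ell)=(X_\ell\varphi)\,\alpha_g/\ell$. Hence $\dot\ell_0=-\ell\,X_\ell\varphi$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Metrics with nonconstant Weyl density}

\begin{lemma}\label{lem:W}
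Let $d\geq2$. The metrics on $D$ for which $W$ is not constant form a $C^0$-open and $C^\infty$-dense set. If $d=2$, then $W$ is constant if and only if $b$ is constant.
\end{lemma}

\begin{proof}
The function $b\mapsto\sum_k(1+2k\cdot b)^{-d-1}$ is symmetric on the open simplex $\{b_j>0,\ \sum b_j=1\}$. It is strictly convex, because each term is convex and the terms with $|k|=1$ have a strictly convex sum. Hence it increases strictly when $(b_1,b_d)$, with $b_1\leq b_d$, is replaced with $(b_1-s,b_d+s)$, $0<s<b_1$. This proves the assertion for $d=2$.

Openness is clear. For density, assume that $W$ is constant. Choose a small ball on which the frequencies have constant multiplicities. Over this ball, $D$ splits smoothly into $d$ planes which are orthogonal for both $g$ and $d\alpha_g$. Let $\chi\geq0$ be a nonzero bump function supported in the ball. By rescaling $g$ on the first and last planes, we replace $(b_1,b_d)$ with $(b_1-\varepsilon\chi,b_d+\varepsilon\chi)$ without changing $\alpha_g$. For small $\varepsilon>0$, the new function $W$ is not constant.
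\end{proof}

\subsection{Unit cotangent bundles}
Let $Y$ be a closed connected negatively curved manifold of dimension $d+1$. Let $M=S^\star Y$, with the Liouville form $\alpha$. The Reeb flow of $\alpha$ is the geodesic flow, which is Anosov. Recall from \cite{An} that the Anosov property is $C^1$-open and that smooth volume-preserving Anosov flows are ergodic.

At a unit covector $v$, the space $D_v$ is identified with $v^\perp\otimes\C$. The Sasaki metric and $d\alpha$ are the real and imaginary parts of a Hermitian product. After multiplication by a constant, this metric satisfies $\alpha_g=\alpha$ and $b_j=1/d$.

\paragraph{Unequal frequencies.}
Let $Y$ be oriented and of dimension three. The rotation of angle $\pi/2$ of $v^\perp$ has two orthogonal eigenlines in $v^\perp\otimes\C$. By rescaling the metric on these two line bundles, we obtain any constant frequencies $(b_1,b_2)$, with $\alpha_g=\alpha$. Theorem \ref{thmA} applies to all these metrics. Only those with $b_1=b_2$ are contact metric structures.

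Assume that $b_2/b_1\notin\{1,2,3\}$. Every metric $\tilde g$ which is $C^2$-close to this one has $\mathcal R_4=\emptyset$. Up to constant factors, its forms $\alpha_{\tilde g}/\ell_k$ are $C^2$-close to $\alpha$, uniformly in $k$. Thus all its $Z_k$ are Anosov, and Theorem \ref{thmB} applies on an open set of metrics.

\paragraph{Proof of Corollary \ref{cor:counter}.}
Let $d\geq2$. Apply the perturbation of Lemma \ref{lem:W} to the normalized Sasaki metric. Then $W$ is not constant, and
$$
\ell_k=1+\frac{2|k|}{d}+2\varepsilon(k_d-k_1)\chi .
$$
Take the Popp measure for $\mu$ and take $\kappa=1$ in \eqref{family}, so that $\alpha_{g_u}=e^{2u}\alpha$. If $\varepsilon$ and the $v_j$ are small enough, the forms $(1+2|k|/d)\,e^{2u}\alpha/\ell_k$ are $C^2$-close to $\alpha$, uniformly in $k$ and $u$. Their Reeb flows are then Anosov. By Theorem \ref{thmC}, almost every $g_u$ is an example. \qed

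\section{The Weyl law and the variance}\label{sec:weyl}

In this section, $K$ is a compact self-adjoint operator and $(\phi_n)$ is an eigenbasis of $L+K$. For a bounded operator $A$, we set
$$
E(A)=\lim_{N\to\infty}\frac1N\sum_{n\leq N}\langle A\phi_n,\phi_n\rangle,\qquad
V(A)=\limsup_{N\to\infty}\frac1N\sum_{n\leq N}|\langle A\phi_n,\phi_n\rangle|^2,
$$
the first one when the limit exists. Note that $V^{1/2}$ is a seminorm and that $V(A)\leq E(A^\star A)$.

We use the Koopman--von Neumann lemma in the following form. If countably many bounded nonnegative sequences have Ces\`aro means tending to $0$, then they all tend to $0$ along a common set of density one. We write $\gamma(f)=\int f\,d\gamma$ for a measure $\gamma$.

\subsection{The Weyl law}
The next statement is a form of known results; see \cite{Me,Ta2,CHT2} for local and microlocal Weyl laws. We deduce it from the residue formula of \cite{Po2}.

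\begin{theorem}\label{thm:weyl}
We have $\lambda_n\sim Cn^{1/(d+1)}$ for some $C>0$. For $A\in\Psi_H^0(M)$ with symbol $a$,
$$
E(A)=\tau(a):=\frac1{2\nu(W)}\sum_\pm\int_M\tr\big(a^\pm (H^\pm)^{-d-1}\big)\,d\nu .
$$
\end{theorem}

\begin{proof}
By polarization we may assume that $A=B^\star B$. Suppose first that $K=0$. We apply property (H6) of Appendix \ref{app}, with the hyperplanes $\xi_0=\pm1$ as a transversal to the dilations. The integral of a Weyl symbol is $(2\pi)^d$ times the trace of its quantization. Hence the residue of $\Tr(AR^s)$ at $s=d+1$ is $C_0\tau(a)$, with $C_0>0$ independent of $A$. Ikehara's theorem gives
\begin{equation}\label{weylsum}
\sum_{\lambda_n\leq\lambda}\langle A\phi_n,\phi_n\rangle=\frac{C_0}{d+1}\,\tau(a)\,\lambda^{d+1}+\mathrm o(\lambda^{d+1}).
\end{equation}

In general, the eigenvalues of $L+K$ and of $L$ differ by at most $\|K\|$. In the formula
$$
e^{-tL}-e^{-t(L+K)}=\int_0^te^{-s(L+K)}Ke^{-(t-s)L}\,ds,
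$$
one of the two times is at least $t/2$. The left-hand side thus has trace norm $\mathrm O(t^{-d})$ as $t\to0$. So $t^{d+1}\Tr(Ae^{-t(L+K)})$ and $t^{d+1}\Tr(Ae^{-tL})$ have the same limit, and Karamata's theorem gives \eqref{weylsum} for $L+K$.

Taking $A=\mathrm{id}$, we get the asymptotics of $\lambda_n$. In particular $[\lambda-1,\lambda+1]$ contains $\mathrm o(\lambda^{d+1})$ eigenvalues, which allows us to pass to sums over $n\leq N$.
\end{proof}

In particular $E(f)=w(f)$ for every smooth function $f$. Hence $w$ is the only possible limit in the QE property.

\subsection{Negligible symbols}
Let $\mathcal H$ be the Hilbert space obtained by completing the bounded measurable symbols for the norm $\|a\|^2=\tau(a^\star a)$. If $\pi_k$ is defined almost everywhere, then
\begin{equation}\label{taupi}
\tau(\varphi\pi_k)=\rho_k\,\nu_k(\varphi),\qquad \|\varphi\pi_k\|^2=\rho_k\,\nu_k(|\varphi|^2)
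\end{equation}
for $\varphi\in L^2(M)$. Let $\mathcal N$ be the closure in $\mathcal H$ of the subspace
$$
\big\{\sigma_0(i[L,A])\ \big|\ A\in\Psi_H^0(M),\ [L,A]\in\Psi_H^0(M)\big\}.
$$

\begin{lemma}\label{lem:N}
For every $B\in\Psi_H^0(M)$, we have $V(B)^{1/2}\leq\operatorname{dist}(\sigma_0(B),\mathcal N)$.
\end{lemma}

\begin{proof}
If $A$ and $[L,A]$ have order $0$, then $A$ preserves the domain of $L$. Since $K$ is compact, $\langle[L,A]\phi_n,\phi_n\rangle=-\langle[K,A]\phi_n,\phi_n\rangle\to0$. By Theorem \ref{thm:weyl},
$$
V(B)=V(B-i[L,A])\leq\|\sigma_0(B)-\sigma_0(i[L,A])\|^2 . \qedhere
$$
\end{proof}

\section{Landau projectors}\label{sec:proj}

\subsection{Almost invariant projectors}

\begin{lemma}\label{lem:proj}
Let $P$ be a symmetric differential operator of order $r$ on an open set $U$, with symbol $p$. Let $\pi$ be a Schwartz symbol made of orthogonal projectors of finite rank, such that $p\pi=e\pi$ for a pair $e$ of smooth real functions. Assume that $p-e$ is invertible on $\ker\pi$, and that $(p-e)^{-1}(1-\pi)$ preserves smooth families of Schwartz functions. Then there is a symmetric $\Pi\in\Psi_H^0(U)$ such that
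$$
\sigma_0(\Pi)=\pi,\qquad\Pi^2\equiv\Pi,\qquad[P,\Pi]\equiv0 .
$$
The same conclusion holds with $(\pi^+,0)$ in place of $\pi$. If $U=M$, one can take for $\Pi$ an orthogonal projector.
\end{lemma}

\begin{proof}
Let $A\in\Psi_H^0$ be symmetric with symbol $\pi$, so that $A^2-A\in\Psi_H^{-1}$. Set
$$
\Pi=\tfrac12+\big(A-\tfrac12\big)\big(1+4(A^2-A)\big)^{-1/2}.
$$
Here and below, power series are summed asymptotically and symmetry is understood modulo smoothing operators. Then $\Pi$ is symmetric, has symbol $\pi$, and satisfies $\Pi^2\equiv\Pi$ and $[P,\Pi]\in\Psi_H^{r-1}$.

Assume that $[P,\Pi]\in\Psi_H^{r-j}$ for some $j\geq1$, and let $c$ be its symbol. From $\Pi^2\equiv\Pi$ we get
\begin{equation}\label{offdiag}
c=c\pi+\pi c,\qquad\text{and hence}\qquad\pi c\pi=0 .
\end{equation}
Moreover $c^\star=-c$. The symbol $z=-(p-e)^{-1}c\pi$ is Schwartz and satisfies $z=(1-\pi)z\pi$. Therefore
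$$
[z-z^\star,\pi]=z+z^\star,\qquad[p,z+z^\star]=-c\pi-\pi c=-c .
$$
Let $S\in\Psi_H^{-j}$ be skew-symmetric with symbol $z-z^\star$. Then $e^S\Pi e^{-S}$ is again symmetric and idempotent modulo smoothing operators. It differs from $\Pi$ by an operator of order $-j$, and its commutator with $P$ has order $r-j-1$. We iterate, take an asymptotic limit, and take its symmetric part. For $(\pi^+,0)$ the proof is the same, with $z^-=0$, since \eqref{offdiag} gives $c^-=0$.

If $U=M$, let $F=\Pi^2-\Pi$, which is smoothing. On the spectrum of $\Pi$ we can write
$$
\mathbf 1_{(1/2,+\infty)}(s)-s=(1-2s)(s^2-s)+(s^2-s)^2\,\vartheta(s)
$$
with $\vartheta$ bounded. Thus $\mathbf 1_{(1/2,+\infty)}(\Pi)-\Pi=(1-2\Pi)F+F\vartheta(\Pi)F$ is smoothing, and we replace $\Pi$ with this spectral projector.
\end{proof}

By Section \ref{sec:bands}, the lemma applies to $P=L$ and $\pi=\pi_k$ when $k$ is isolated. On $M\setminus\mathcal R_3$, it also applies to every $\pi_k$ when $p=H'$ or $p=\varsigma H'$.

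\subsection{Projectors through crossings}
This subsection is used only for Theorem \ref{thmB}. Let $U=M\setminus\mathcal R_3$. A symbol $a$ on $U$ has \emph{weight} $m\in\Z^d$ if $[H',a]=2(m\cdot\beta)a$. The weight is defined modulo $\Gamma$. Such a symbol shifts the multi-indices of the Hermite functions by elements of $m+\Gamma$, and so
\begin{equation}\label{weight}
[H,a]=2(m\cdot b)\,a .
\end{equation}
By expanding in creation and annihilation operators, a polynomial symbol $y$ of degree at most $r$ is written as a sum of symbols $y_m$ of weight $m$, with $|m|\leq r$. We keep one term for each class modulo $\Gamma$. The decomposition is then unique. Its terms are smooth on $U$, of degree at most $r$, and are even or odd if $y$ is.

\begin{proposition}\label{prop:cross}
For every $k$, there is $\Pi\in\Psi_H^0(U)$, with symbol $\pi_k$, such that $\Pi^2\equiv\Pi$ and $[L,\Pi]\in\Psi_H^0(U)$. The symbol of $i[L,\Pi]$ is a finite sum of Schwartz symbols $c_m$ of weights $m\notin\Gamma$, with $|m|\leq4$.
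\end{proposition}

\begin{proof}
Since $[H,H']=0$, the differential operator $[L,L']$ has order $3$. Let $y$ be its symbol.

\medskip
\noindent\emph{First step: $y^+$ has no component of weight $0$.}
Let $l\in\N^d$ and $\pi=(\pi_l^+,0)$. Let $\Pi'$ be given by Lemma \ref{lem:proj} for $L'$ and $\pi$. The operator $B=\Pi'(L-T_{\ell_l})\Pi'$ has order $1$, because $H\pi=\ell_l\pi$. Since $B\equiv\Pi'B\Pi'$, we have $\sigma_1(B)=\pi\sigma_1(B)\pi$, and this symbol commutes with $H'$. Hence
$$
[B,L']\equiv\Pi'[L,L']\Pi'-\Pi'[T_{\ell_l},L']\Pi'
$$
has order $2$. The last term has order $2$ by Lemma \ref{lem:contact}. Therefore $\pi_l^+y^+\pi_l^+=0$ for every $l$, which is the claim.

\medskip
\noindent\emph{Second step: an operator which almost commutes with $L$.}
On $U$, we have $m\cdot b\neq0$ whenever $m\notin\Gamma$ and $|m|\leq3$. Let $G$ be a differential operator of order $3$ such that
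$$
\sigma_3(G)^+=-\sum_{m\notin\Gamma}\frac{y_m^+}{2\,m\cdot b}.
$$
We have
$$
[L,T_1L'+G]=[L,T_1]L'+T_1[L,L']+[L,G].
$$
The first term has order $4$ by Lemma \ref{lem:contact}. The sum of the other two is a differential operator of order $5$. The $+$ component of its symbol vanishes by \eqref{weight} and the first step, so it has order $4$ by (H4). Let $P$ be the symmetric part of $T_1L'+G$. Then $P$ has order $4$ and symbol $\varsigma H'$, and $i[P,L]$ is a differential operator of order $4$. Let $y'$ be the symbol of the latter.

\medskip
\noindent\emph{Third step: conclusion.}
Let $\Pi$ be given by Lemma \ref{lem:proj} for $P$ and $\pi_k$. Set $C=i[L,\Pi]$, which has order $1$. By the Jacobi identity,
\begin{equation}\label{jacobi}
[P,C]\equiv\big[\,i[P,L],\Pi\,\big]\in\Psi_H^4 .
\end{equation}
Thus $\sigma_1(C)$ commutes with $H'$, and hence with $\pi_k$. It also satisfies \eqref{offdiag}, so it vanishes. Therefore $C$ has order $0$. Its symbol $c$ satisfies \eqref{offdiag}, and \eqref{jacobi} gives $\varsigma[H',c]=[y',\pi_k]$. The component of $y'$ of weight $0$ commutes with $\pi_k$. For the other components, set
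$$
c_m=\frac{\varsigma\,[y'_m,\pi_k]}{2\,m\cdot\beta}.
$$
Then $c-\sum c_m$ commutes with $H'$ and satisfies \eqref{offdiag}, so it vanishes too.
\end{proof}

\section{Variance estimate and proofs of Theorems \ref{thmA} and \ref{thmB}}\label{sec:var}

Both theorems follow from the next proposition, which is proved in Section \ref{sec:proofprop}.

\begin{proposition}\label{prop:main}
Let $k\in\N^d$. Assume one of the following:
\begin{enumerate}
\item[(a)] $k$ is isolated and $Z_k$ is ergodic on $M$;
\item[(b)] $\mathcal R_4$ has measure zero and $Z_k$ is ergodic on $M\setminus\mathcal R_3$.
\end{enumerate}
Then $(f-\nu_k(f))\pi_k\in\mathcal N$ for every $f\in C^\infty(M)$.
\end{proposition}

Under the assumptions of either theorem, the proposition applies to every $k$. The series $\sum_{k\in\mathcal I}\pi_k$ is orthogonal and converges to $1$ in $\mathcal H$, so we obtain
\begin{equation}\label{inN}
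f-\sum_{k\in\mathcal I}\nu_k(f)\,\pi_k\in\mathcal N .
\end{equation}

\paragraph{Proof of Theorem \ref{thmA}.}
All levels are isolated, each $Z_k$ is a constant multiple of $Z$, and $\nu_k=\nu$. By \eqref{inN} and Lemma \ref{lem:N}, we have $V(f-\nu(f))=0$ for every smooth $f$ and every eigenbasis of $L+K$. The first assertion follows by applying the Koopman--von Neumann lemma to a countable dense set of functions.

Let now $K=0$, and let $A$ be a classical pseudo-differential operator of order $0$. It is shown in \cite[Section 4.3]{CHT1}, for any sR structure with $D\neq TM$, that the Ces\`aro means of $|\langle A\phi_n,\phi_n\rangle|$ tend to $0$ if $a$ vanishes near $\Sigma=D^\perp$. We also have $\limsup|\langle A\phi_n,\phi_n\rangle|\leq\sup|a|$. By approximation, $V(A)=0$ whenever $a$ vanishes on $\Sigma$.

If $a$ is even, it agrees on $\Sigma$ with the function $f(q)=a(q,\alpha_g(q))$. Hence $V(A-\nu(f))=V(f-\nu(f))=0$. If the $\phi_n$ are real-valued, we can replace $A$ with the half-sum of $A$ and its transpose, whose symbol is the even part of $a$. We conclude by using a countable dense set of symbols. \qed

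\paragraph{Proof of Theorem \ref{thmB}.}
Let $\mathcal C$ be the closed convex hull of the $\nu_k$, and let $\eta>0$. Choose a finite set $F\subset\mathcal I$ and $\chi\in C_c^\infty(M\setminus\mathcal R_3,[0,1])$ such that $\|1-\chi^2\sum_{k\in F}\pi_k\|\leq\eta$. For $k\in F$, let $B_k\in\Psi_H^0(M)$ have symbol $\chi\pi_k$. By \eqref{inN} and Lemma \ref{lem:N},
\begin{equation}\label{approx}
V\Big(f-\sum_{k\in F}\nu_k(f)B_k^\star B_k\Big)^{1/2}\leq\eta\|f\|_\infty .
\end{equation}
Write $\sum_{k\in F}\|B_k\phi_n\|^2\nu_k=s_n\gamma_n$, with $s_n\geq0$ and $\gamma_n\in\mathcal C$. For $f=1$, \eqref{approx} shows that the quadratic means of $1-s_n$ are asymptotically at most $\eta$. Hence
$$
\limsup_{N\to\infty}\frac1N\sum_{n\leq N}\big|\langle f\phi_n,\phi_n\rangle-\gamma_n(f)\big|\leq2\eta\|f\|_\infty .
$$
We metrize weak convergence by $\sum_{j\geq1}2^{-j}|\gamma(f_j)-\gamma'(f_j)|$, where the $f_j$ are smooth and dense in the unit ball of $C^0(M)$. The Ces\`aro means of the distance from $|\phi_n|^2\mu$ to $\mathcal C$ then have upper limit at most $2\eta$. Since $\eta$ is arbitrary, this distance tends to $0$ along a set of density one. \qed

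\subsection{The transport lemma}

\begin{lemma}\label{lem:transport}
Let $(\ell,\pi)$ be a band over $U$. Let $\Pi\in\Psi_H^0(U)$ have symbol $\pi$ and satisfy $\Pi^2\equiv\Pi$. Assume that $i[L,\Pi]$ has order $0$, with symbol $c$. For $\varphi\in C_c^\infty(U,\R)$, set
$$
A_\varphi=\Pi\,T_{\ell\varphi}\,\Pi\,R .
$$
Then $A_\varphi$ and $[L,A_\varphi]$ belong to $\Psi_H^0(M)$, and
\begin{equation}\label{transport}
\sigma_0(A_\varphi)=\varsigma\varphi\pi,\qquad
\sigma_0(i[L,A_\varphi])=(X_\ell\varphi)\,\pi+\varsigma\ell\varphi\,cH^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\Pi$ is properly supported, the kernel of $\Pi T_{\ell\varphi}\Pi$ has compact support in $U\times U$. This operator thus extends by zero to $M$. As $L$ commutes with $R$,
$$
i[L,A_\varphi]=\Big(\Pi\,i[L,T_{\ell\varphi}]\,\Pi+i[L,\Pi]\,T_{\ell\varphi}\Pi+\Pi T_{\ell\varphi}\,i[L,\Pi]\Big)R .
$$
The three terms in parentheses have order $2$. The first has symbol $\ell(X_\ell\varphi)\pi$, by Lemma \ref{lem:contact}. The sum of the other two has symbol $\varsigma\ell\varphi(c\pi+\pi c)=\varsigma\ell\varphi c$. It remains to use $\pi H^{-1}=\ell^{-1}\pi$.
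\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}\label{sec:proofprop}
In case (a), we take $U=M$ and the projector given by Lemma \ref{lem:proj} for $L$ and $\pi_k$. Then $c=0$.

In case (b), we take $U=M\setminus\mathcal R_3$ and the operator $\Pi$ of Proposition \ref{prop:cross}. We claim that the last term of \eqref{transport} belongs to $\mathcal N$. Let $\chi\in C_c^\infty(M\setminus\mathcal R_4,[0,1])$, and let $A\in\Psi_H^{-2}(M)$ have the Schwartz symbol
$$
\varsigma\chi\ell_k\varphi\sum_m\frac{c_mH^{-1}}{2i\,m\cdot b}.
$$
By \eqref{weight}, $\sigma_0(i[L,A])=\varsigma\chi\ell_k\varphi\,cH^{-1}$. Since $\mathcal R_4$ is closed and has measure zero, we can let $\chi$ tend to $1$ almost everywhere. The claim follows by dominated convergence.

In both cases, \eqref{transport} now shows that $(Z_k\varphi)\pi_k\in\mathcal N$ for every $\varphi\in C_c^\infty(U)$. Since $Z_k$ preserves $\nu_k$, the orthogonal complement of $Z_kC_c^\infty(U)$ in $L^2(\nu_k)$ consists of the solutions of $Z_kh=0$ in $\mathcal D'(U)$. By ergodicity, these are the constants. Hence $f-\nu_k(f)$ is a limit in $L^2(\nu_k)$ of functions $Z_k\varphi$, and \eqref{taupi} gives the result. \qed

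\section{Proof of Theorem \ref{thmC}}\label{sec:C}

The main point is that, for almost every $u$, smoothing perturbations do not affect the distribution of the eigenfunctions.

\begin{proposition}\label{prop:stab}
For almost every $u$, the following holds. Let $K$ be any self-adjoint smoothing operator on $L^2(M,\mu_u)$. Let $(\phi_n)$ be any eigenbasis of $L_u$, and let $(\psi_n)$ be any eigenbasis of $L_u+K$. Then $(|\phi_n|^2-|\psi_n|^2)\mu_u$ tends weakly to $0$.
\end{proposition}

We first deduce Theorem \ref{thmC}. Fix such a $u$ and drop it from the notation. Let $k$ be isolated, and let $\Pi$ be the orthogonal projector given by Lemma \ref{lem:proj} for $L$ and $\pi_k$. The operator
\begin{equation}\label{defK}
K=-\Pi L(1-\Pi)-(1-\Pi)L\Pi
\end{equation}
is smoothing and self-adjoint, and $L+K$ commutes with $\Pi$. Choose an eigenbasis $(\psi_n)$ of $L+K$ made of eigenvectors of $\Pi$, and set $S_k=\{n\mid\Pi\psi_n=\psi_n\}$.

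For this basis, Theorem \ref{thm:weyl} and \eqref{taupi} give $E(f\Pi)=\rho_k\nu_k(f)$. Hence $S_k$ has density $\rho_k$, and the Ces\`aro means of $|\psi_n|^2\mu$ along $S_k$ converge to $\nu_k$. If $Z_k$ is ergodic, then $V((f-\nu_k(f))\Pi)=0$ by Proposition \ref{prop:main} and Lemma \ref{lem:N}. After removing a set of density zero from $S_k$, we then have $|\psi_n|^2\mu\to\nu_k$ along $S_k$. Proposition \ref{prop:stab} transfers these properties to $(\phi_n)$, which proves the first assertion.

If $(\phi_n)$ has the QE property, its limit is $w$ by Theorem \ref{thm:weyl}. Since $S_0$ has positive density, the limit is also $\nu_0=\nu$. Hence $W$ is constant. This proves the second assertion. \qed

\subsection{Sums of eigenvalues}
Let $Q_t$, $t\in[-2,2]$, be closed nonnegative quadratic forms on a Hilbert space, with a common domain and discrete spectrum. Assume that the forms $Q_t+\|\cdot\|^2$ are uniformly equivalent, that $t\mapsto Q_t(\phi)$ is $C^2$, and that
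$$
|\dot Q_t(\phi)|+|\ddot Q_t(\phi)|\leq C\big(Q_t(\phi)+\|\phi\|^2\big),\qquad\lambda_n(t)\leq Cn .
$$
For a finite orthonormal family $F$ in the domain, we write $Q_t(F)=\sum_{\phi\in F}Q_t(\phi)$, and similarly for $\dot Q_t$. By Ky Fan's principle,
$$
\Lambda_N(t):=\sum_{n\leq N}\lambda_n(t)=\min_{\#F=N}Q_t(F).
$$
We call an orthonormal sequence $(\psi_n)$ \emph{almost minimizing at $t$} if $\sum_{n\leq N}Q_t(\psi_n)=\Lambda_N(t)+\mathrm O(N^{-5})$.

\begin{lemma}\label{lem:sums}
For almost every $t\in[-1,1]$, any two sequences $(\phi_n)$ and $(\psi_n)$ which are almost minimizing at $t$ satisfy $\dot Q_t(\phi_n)-\dot Q_t(\psi_n)\to0$. More precisely, this holds whenever
$$
\Delta_N(t):=N^4\big(2\Lambda_N(t)-\Lambda_N(t+N^{-4})-\Lambda_N(t-N^{-4})\big)\longrightarrow0,
$$
and this condition is satisfied almost everywhere.
\end{lemma}

\begin{proof}
Set $\delta=N^{-4}$. Let $F$ have $N$ elements and satisfy $Q_t(F)\leq\Lambda_N(t)+\varepsilon$, with $0\leq\varepsilon\leq1$. By Taylor's formula,
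$$
\Lambda_N(t\pm\delta)\leq Q_{t\pm\delta}(F)\leq\Lambda_N(t)+\varepsilon\pm\delta\,\dot Q_t(F)+C\delta^2N^2 .
$$
With $\eta=\varepsilon N^4+CN^{-2}$, this gives
\begin{equation}\label{interval}
\frac{\Lambda_N(t+\delta)-\Lambda_N(t)}{\delta}-\eta\ \leq\ \dot Q_t(F)\ \leq\ \frac{\Lambda_N(t)-\Lambda_N(t-\delta)}{\delta}+\eta .
\end{equation}
This interval has length $\Delta_N(t)+2\eta$. Taking $\varepsilon=0$, we get $\Delta_N\geq-2CN^{-2}$.

The function $\Lambda_N$ is Lipschitz with constant $\mathrm O(N^2)$. Therefore
$$
\int_{-1}^1\Delta_N\,dt=\Big(\int_{-1-\delta}^{-1}-\int_{1-\delta}^1\Big)\frac{\Lambda_N(t+\delta)-\Lambda_N(t)}{\delta}\,dt=\mathrm O(N^{-2}).
$$
Together with the lower bound, this yields $\int_{-1}^1|\Delta_N|\,dt=\mathrm O(N^{-2})$. Summing over $N$, we see that $\Delta_N(t)\to0$ almost everywhere.

At such a point $t$, apply \eqref{interval} to the first $N$ terms of each sequence, with $\varepsilon=\mathrm O(N^{-5})$. We obtain $\sum_{n\leq N}(\dot Q_t(\phi_n)-\dot Q_t(\psi_n))\to0$. The general term of this series thus tends to $0$.
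\end{proof}

\subsection{Proof of Proposition \ref{prop:stab}}
Multiplication by $e^{(d+1)u}$ is unitary from $L^2(\mu_u)$ onto $L^2(\mu)$. It turns the quadratic form of $L_u$ into
$$
Q_u(\phi)=\int_Me^{-2\kappa u}\,\big|\nabla\phi-(d+1)\phi\nabla u\big|_g^2\,d\mu .
$$
When one coordinate $t_j$ varies and the others are fixed, this family satisfies the assumptions of Lemma \ref{lem:sums}. The condition $\Delta_N\to0$ defines a Borel set of parameters. By Fubini's theorem, for almost every $u$ it holds in all the directions $v_j$ simultaneously. We fix such a $u$ and rename $(g_u,\mu_u)$ as $(g,\mu)$, so that $u=0$.

The basis $(\phi_n)$ is almost minimizing. Let us check that $(\psi_n)$ is too. Ky Fan's principle for $L+K$ gives
\begin{align*}
0\leq\sum_{n\leq N}\langle L\psi_n,\psi_n\rangle-\Lambda_N
&\leq\sum_{n\leq N}\big(\langle K\phi_n,\phi_n\rangle-\langle K\psi_n,\psi_n\rangle\big)\\
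&=\sum_{n>N}\big(\langle K\psi_n,\psi_n\rangle-\langle K\phi_n,\phi_n\rangle\big),
\end{align*}
because both full series add up to $\Tr K$. The operators $KL^r$ and $K(L+K)^r$ are bounded for every $r$, and the eigenvalues grow like $n^{1/(d+1)}$. Hence the last sum is $\mathrm O(N^{-\infty})$.

It follows that $\dot Q(\phi_n)-\dot Q(\psi_n)\to0$, where $\dot Q$ is the derivative in any of the directions $v=v_j$. Integrating by parts, we find
$$
\dot Q(\phi)=-2\kappa\operatorname{Re}\langle vL\phi,\phi\rangle+(d+1-\kappa)\int_M(\triangle_{sR}v)\,|\phi|^2\,d\mu .
$$
Set $\gamma_n=(|\phi_n|^2-|\psi_n|^2)\mu$. These measures have total variation at most $2$, and $\gamma_n(1)=0$.

If $\kappa=0$, we get $\gamma_n(\triangle_{sR}v_j)\to0$ for every $j$. By hypoellipticity, $\triangle_{sR}$ maps $C^\infty(M)$ onto the smooth functions of zero mean. Thus the $\triangle_{sR}v_j$ and the constants span a dense subspace of $C^0(M)$, and $\gamma_n\to0$.

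If $\kappa=1$, we use that $\|(L-\lambda_n)\psi_n\|\leq2\|K\|$, where $\lambda_n$ is the $n$-th eigenvalue of $L$. We get $\lambda_n\gamma_n(v_j)=\mathrm O(1)$ for every $j$, and again $\gamma_n\to0$. \qed

\section{Proof of Theorem \ref{thmD}}\label{sec:D}

The second assertion follows from the first, Theorem \ref{thmA} and Lemma \ref{lem:W}. Assume that QE is stable. Consider the operator \eqref{defK} for $k=0$, with its eigenbasis $(\psi_n)$. As in Section \ref{sec:C}, the limit measure of this basis is both $w$ and $\nu$. Hence $W$ is constant.

Suppose that the Reeb flow is not ergodic. We construct a compact perturbation for which QE fails. Let $h$ be a real invariant function with $\nu(h)=0$ and $\nu(h^2)=1$. Choose a real smooth function $f$ such that
$$
|f|\leq1,\qquad\nu(f)=0,\qquad\gamma:=\tfrac12\rho_0\,\nu(fh)>0 .
$$
Fix an eigenbasis $(\phi_n)$ of $L$, and write $A_{mn}=\langle A\phi_n,\phi_m\rangle$. Given a partition of $\R$ into intervals, write $m\sim n$ if $\lambda_m$ and $\lambda_n$ lie in the same interval.

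\paragraph{First step.} \emph{For every $\eta\in(0,1]$ and every large enough $N$, there is a partition into intervals of length $\eta$ such that}
\begin{equation}\label{blocks}
\frac1N\sum_{n\leq N}\sum_{m\sim n}|f_{mn}|^2\geq\frac{\gamma^2}{16}.
\end{equation}

The space $C^\infty(M)$ is invariant under the Reeb flow, so it is a core for $Z$ in $L^2(\nu)$. Hence there are real smooth functions $\varphi$ with $\varphi-h$ and $Z\varphi$ arbitrarily small in $L^2$. Let $\pi=(\pi_0^+,0)$, let $\Pi$ be given by Lemma \ref{lem:proj} for $L$ and $\pi$, and let $A=A_\varphi$. By Lemma \ref{lem:transport}, $A$ has symbol $\varphi\pi$ and $i[L,A]$ has symbol $(Z\varphi)\pi$. By Theorem \ref{thm:weyl}, we can choose $\varphi$ so that
$$
E(A^\star A)<1,\qquad E(fA)>\frac\gamma2,\qquad E\big([L,A]^\star[L,A]\big)^{1/2}<\frac{\eta\gamma^2}{16}.
$$
Cut $\R$ at the points of $s+\eta\Z$, with $s$ uniformly distributed in $[0,\eta)$. The probability that $m\not\sim n$ is at most $|\lambda_m-\lambda_n|/\eta$. By the Cauchy--Schwarz inequality, the expectation of $\frac1N\sum_{n\leq N}\sum_{m\not\sim n}|A_{mn}|^2$ is at most
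$$
\frac1\eta\Big(\frac1N\sum_{n\leq N}\|A\phi_n\|^2\Big)^{1/2}\Big(\frac1N\sum_{n\leq N}\|[L,A]\phi_n\|^2\Big)^{1/2}.
$$
For large $N$ this is less than $\gamma^2/16$, and we choose an $s$ for which the random sum obeys the same bound. Splitting $\langle fA\phi_n,\phi_n\rangle=\sum_mA_{mn}\overline{f_{mn}}$ according to whether $m\sim n$, we get, for large $N$,
$$
\frac\gamma2\leq\frac1N\Big|\sum_{n\leq N}\langle fA\phi_n,\phi_n\rangle\Big|\leq\Big(\frac1N\sum_{n\leq N}\sum_{m\sim n}|f_{mn}|^2\Big)^{1/2}+\frac\gamma4 .
$$
This is \eqref{blocks}.

\paragraph{Second step.}
For $r=1,2,\dots$, apply the first step with $\eta=1/r$ and $N=N_r$. Set $\omega_r=\lambda_{N_r}+1$ and $\omega_0=-1$. We let $N_r$ grow so fast that $\omega_r>\omega_{r-1}$ and $\#\{n\mid\lambda_n\leq\omega_{r-1}+1\}=\mathrm o(N_r)$. Using the $r$-th partition on $(\omega_{r-1},\omega_r]$, we obtain a single partition of the spectrum into blocks whose diameters tend to $0$.

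In \eqref{blocks} for $N=N_r$, passing to this partition changes only the terms with $\lambda_n\leq\omega_{r-1}+1$. Each such $n$ contributes at most $1$ to the double sum. Moreover $N_r':=\#\{n\mid\lambda_n\leq\omega_r\}$ is equivalent to $N_r$, by Theorem \ref{thm:weyl}.

On the spectral subspace of each block, define $K$ so that $L+K$ is the scalar operator given by the smallest eigenvalue of the block. Then $K$ is compact and self-adjoint. In each of these subspaces, choose an orthonormal basis diagonalizing the compression of $f$. This gives an eigenbasis $(\psi_n)$ of $L+K$ such that
$$
\sum_{n\leq N_r'}|\langle f\psi_n,\psi_n\rangle|^2=\sum_{n\leq N_r'}\sum_{m\sim n}|f_{mn}|^2\geq\Big(\frac{\gamma^2}{16}-\mathrm o(1)\Big)N_r' .
$$
Thus $V(f)>0$ for this basis. But QE would give $V(f)=0$, since $w(f)=\nu(f)=0$. This contradiction proves the theorem. \qed

\appendix

\section{Appendix: the Heisenberg calculus}\label{app}

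The calculus is due to Beals--Greiner \cite{BG} and Taylor \cite{Ta1}. We use the invariant principal symbol of \cite[Chapter 3]{Po1}. For $U\subset M$ open and $r\in\Z$, we denote by $\Psi_H^r(U)$ the space of properly supported Heisenberg operators of order $r$.

The splitting $TM=\R Z\oplus D$ gives dual variables $(\xi_0,\xi')\in\R\times D_q^\star$. The principal symbol of $A\in\Psi_H^r(U)$ is smooth outside the zero section, and is homogeneous of degree $r$ for the dilations $(t^2\xi_0,t\xi')$. It is the Fourier transform, in exponential coordinates, of a convolution kernel on the tangent Heisenberg group. Every such homogeneous function is a principal symbol.

We denote by $a^\pm$ the restrictions of the symbol to $\xi_0=\pm1$. They are the Weyl symbols of the images of the kernel in the two Schr\"odinger representations. So composition corresponds to the Moyal products associated with $\pm d\alpha_g$. In a local symplectic frame of $D$, we regard $a^\pm(q)$ as operators on $L^2(\R^d)$. A change of frame conjugates them by metaplectic operators, so that traces and spectra are well defined. We use the following properties.

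\begin{enumerate}
\item[(H1)] The spaces $\Psi_H^r(U)$ form a filtered algebra, stable under adjoints and asymptotic sums. Their intersection consists of the smoothing operators. The symbol respects products and adjoints, and the kernel of $\sigma_r$ is $\Psi_H^{r-1}(U)$. Symbols preserve smooth families of Schwartz functions on $\R^d$.

\item[(H2)] The operators of $\Psi_H^0(M)$ are bounded on $L^2(M)$. Their symbols are uniformly bounded on $L^2(\R^d)$.

\item[(H3)] Every Schwartz symbol is the symbol of an operator of any prescribed order. Indeed, its homogeneous extension is smooth, and flat along $\xi_0=0$.

\item[(H4)] The symbol of a differential operator of order $r$ is a homogeneous polynomial in $(\xi_0,\xi')$. Hence $a^\pm$ are polynomials of degree at most $r$ with the parity of $r$, and $a^+$ determines $a^-$. Every smooth family of such polynomials occurs as $a^+$.

\item[(H5)] The operator $L$ is hypoelliptic and essentially self-adjoint on $C^\infty(M)$. Its kernel consists of the constants, and $R=(L+1)^{-1}\in\Psi_H^{-2}(M)$.

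\item[(H6)] Let $A\in\Psi_H^0(M)$. The function $\Tr(AR^s)$, defined for $\operatorname{Re}s>d+1$, extends meromorphically to $\C$, with at most simple poles, located in $d+1-\frac12\N$. Its residue at $d+1$ is a positive dimensional constant times the noncommutative residue of $AR^{d+1}$. This operator has the critical order $-(2d+2)$. Up to a positive dimensional constant, its noncommutative residue is the integral of its principal symbol over a hypersurface of $T^\star M$ transverse to the dilations, against the Liouville volume contracted with the generator of the dilations. See \cite[Section 3]{Po2} together with \cite[Chapter 5]{Po1}, and also \cite[Section 7]{DH}.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{An} D.~V. Anosov, \emph{Geodesic flows on closed Riemannian manifolds of negative curvature}, Trudy Mat. Inst. Steklov. 90 (1967).

\bibitem{AR} V. Arnaiz, G. Rivi\`ere, \emph{Quantum limits of perturbed sub-Riemannian contact Laplacians in dimension 3}, arXiv:2306.10757.

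\bibitem{BG} R. Beals, P. Greiner, \emph{Calculus on Heisenberg manifolds}, Ann. of Math. Studies 119, Princeton University Press, 1988.

\bibitem{Be} L. Benedetto, \emph{Quantum ergodicity for contact metric structures}, arXiv:2507.18216.

\bibitem{BoG} J. Bolte, R. Glaser, \emph{A semiclassical Egorov theorem and quantum ergodicity for matrix valued operators}, Comm. Math. Phys. 247 (2004).

\bibitem{BdMG} L. Boutet de Monvel, V. Guillemin, \emph{The spectral theory of Toeplitz operators}, Ann. of Math. Studies 99, Princeton University Press, 1981.

\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Ergodicit\'e et fonctions propres du laplacien}, Comm. Math. Phys. 102 (1985).

\bibitem{CHT1} Y. Colin de Verdi\`ere, L. Hillairet, E. Tr\'elat, \emph{Spectral asymptotics for sub-Riemannian Laplacians. I: quantum ergodicity and quantum limits in the 3D contact case}, Duke Math. J. 167 (2018), arXiv:1504.07112.

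\bibitem{CHT2} Y. Colin de Verdi\`ere, L. Hillairet, E. Tr\'elat, \emph{Spectral asymptotics for sub-Riemannian Laplacians}, arXiv:2212.02920.

\bibitem{DH} S. Dave, S. Haller, \emph{The heat asymptotics on filtered manifolds}, J. Geom. Anal. 30 (2020), arXiv:1712.07104.

\bibitem{Go} S. Gomes, \emph{Percival's conjecture for the Bunimovich mushroom billiard}, Nonlinearity 31 (2018), arXiv:1504.07332.

\bibitem{Ha} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, with an appendix by A. Hassell and L. Hillairet, Ann. of Math. 171 (2010).

\bibitem{Le} C. Letrouit, \emph{Quantum limits of sub-Laplacians via joint spectral calculus}, arXiv:2007.00910.

\bibitem{Me} G. M\'etivier, \emph{Fonction spectrale et valeurs propres d'une classe d'op\'erateurs non elliptiques}, Comm. Partial Differential Equations 1 (1976).

\bibitem{NS} G. Nenciu, V. Sordoni, \emph{Semiclassical limit for multistate Klein--Gordon systems: almost invariant subspaces, and scattering theory}, J. Math. Phys. 45 (2004).

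\bibitem{Po1} R. Ponge, \emph{Heisenberg calculus and spectral theory of hypoelliptic operators on Heisenberg manifolds}, Mem. Amer. Math. Soc. 194 (2008).

\bibitem{Po2} R. Ponge, \emph{Noncommutative residue for Heisenberg manifolds. Applications in CR and contact geometry}, J. Funct. Anal. 252 (2007), arXiv:math/0607296.

\bibitem{Sa} N. Savale, \emph{Spectrum and abnormals in sub-Riemannian geometry: the 4D quasi-contact case}, arXiv:1909.00409.

\bibitem{Sh} A.~I. Shnirelman, \emph{Ergodic properties of eigenfunctions}, Uspekhi Mat. Nauk 29 (1974).

\bibitem{Su} T. Sunada, \emph{Quantum ergodicity}, in Progress in inverse spectral geometry, Birkh\"auser, 1997.

\bibitem{Ta1} M. Taylor, \emph{Noncommutative microlocal analysis. I}, Mem. Amer. Math. Soc. 52 (1984).

\bibitem{Ta2} M. Taylor, \emph{Microlocal Weyl formula on contact manifolds}, Comm. Partial Differential Equations 45 (2020).

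\bibitem{Ze1} S. Zelditch, \emph{Uniform distribution of eigenfunctions on compact hyperbolic surfaces}, Duke Math. J. 55 (1987).

\bibitem{Ze2} S. Zelditch, \emph{Quantum ergodicity of $C^*$ dynamical systems}, Comm. Math. Phys. 177 (1996).

\end{thebibliography}

\end{document}
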